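\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\ONE}{{\mathbf 1}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Pp}{\mathsf P}
\newcommand{\Mc}{{\mathcal M}}
\newcommand{\Bc}{{\mathcal B}}
\newcommand{\Hc}{{\mathcal H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\mathop{\mathrm{tr}}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dbl}[1]{\big[\!\big[#1\big]\!\big]}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\title[Uniformly elliptic equations without a homogenized limit]{Uniformly elliptic equations in mixing media without a homogenized limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use Poissonian channels cut out by Riesz products to build smooth, polynomially mixing stationary media in which uniformly elliptic equations almost surely fail to homogenize. The examples cover nonlocal Isaacs equations of every order and second order equations with oscillating Dirichlet or Neumann data. We also show that an integral Aleksandrov--Bakelman--Pucci estimate is false for general nonlocal kernels and true, with a logarithmic modulus, for homogeneous ones.
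\end{abstract}

\maketitle

\section{Introduction and the main results}

Let $d\ge1$, $\sigma\in(0,2)$ and $0<\lambda\le\Lambda$. Write $\delta u(x,y)=u(x+y)+u(x-y)-2u(x)$ and consider the linear operators
\begin{equation}\label{eq:L}
Lu(x)=\int_{\R^d}\delta u(x,y)\,\frac{a(x,y)}{|y|^{d+\sigma}}\,dy,
\qquad \lambda\le a(x,y)=a(x,-y)\le\Lambda,
\end{equation}
with $a$ measurable. Their pointwise supremum and infimum are denoted by $\Mc^+$ and $\Mc^-$. Following \cite{CS}, an operator $I$ is called uniformly elliptic if $\Mc^-(u-v)\le Iu-Iv\le\Mc^+(u-v)$. Given such an operator and a stationary random field $f$ on $\R^d$, let $u^\eps$ solve
\begin{equation}\label{eq:nonlocal}
-Iu^\eps=f(x/\eps)\ \text{ in }B_1,\qquad u^\eps=0\ \text{ outside }B_1 .
\end{equation}
For $d\ge2$, we will also consider a uniformly elliptic second order equation in a strip, with a stationary field $f$ on $\R^{d-1}$ as the boundary data:
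\begin{equation}\label{eq:boundary}
\begin{cases}
F(D^2u^\eps)=0, & 0<x_d<1,\\
\Bc u^\eps=f(x'/\eps), & x_d=0,\\
u^\eps=0, & x_d=1.
\end{cases}
\end{equation}
Here $x=(x',x_d)$, and $\Bc u=u$ (Dirichlet) or $\Bc u=-\partial_du$ (Neumann). By a solution we mean the bounded continuous viscosity solution; see \cite{CS,Mou} and \cite{CIL,FKS} for well-posedness. The homogenization problem asks whether $u^\eps$ converges as $\eps\to0$.

\medskip

For second order uniformly elliptic equations with randomness in the interior, the answer is positive in every stationary ergodic medium, with no convexity required \cite{PV,CSW}. The proof rests on the Aleksandrov--Bakelman--Pucci (ABP) estimate, by which a set of small measure has a small effect on the solution. Schwab \cite{Sch} extended the theorem to nonlocal equations in which $a(x,y)$ is a quadratic form in $y/|y|$, using the ABP estimate of Guillen and Schwab \cite{GS} for that class. Whether even a qualitative estimate of this kind holds for all kernels \eqref{eq:L} is listed as an open problem in \cite{Wiki}. For \eqref{eq:boundary}, Feldman, Kim and Souganidis \cite{FKS} proved homogenization under quantitative assumptions on the medium and additional conditions on $F$. To our knowledge, it has remained open whether ergodicity, or mixing, is enough for \eqref{eq:nonlocal} with a general $I$, or for \eqref{eq:boundary}.

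Counterexamples are known for Hamilton--Jacobi equations, with or without vanishing viscosity \cite{Zil,FS,FFZ,Jin}, and for the flow of a random vector field \cite{BL}. (A positive result for Bellman equations with a vanishing nonlocal term is in \cite{JZ}.) In those problems the large-scale motion is of first order, so a trajectory can be locked in a narrow straight channel. Uniform ellipticity rules this out. Our aim is to show that homogenization fails nevertheless.

We call a stationary field $f$ a \textit{mixing medium} if $|f|\le1$, $f$ is smooth with deterministic bounds on all its derivatives, and there is $\tau>0$ such that for every $r>0$,
\begin{equation}\label{eq:mixing}
|\Pp(A\cap A')-\Pp(A)\Pp(A')|\le C_r|y|^{-\tau}
\end{equation}
whenever $A$ is determined by $f|_{B_r(0)}$ and $A'$ by $f|_{B_r(y)}$. This is polynomial mixing in the sense of \cite{Zil,BL}. It implies strong mixing and ergodicity.

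Our nonlocal operator is
\begin{equation}\label{eq:I}
Iu(x)=\int_{\R^d}\Big(\delta u(x,y)+\gamma c\,|\delta u(x,y)|-\gamma\,|\delta u(x,y)+\delta u(x,2y)|\Big)\frac{dy}{|y|^{d+\sigma}},
\end{equation}
where $0<c<1+2^\sigma$ and $\gamma>0$. It is the infimum over $\beta$ of the supremum over $\alpha$ of the operators \eqref{eq:L} with
\[
a(y)=1+\gamma\big(c\alpha(y)-\beta(y)-2^\sigma\beta(y/2)\big),
\]
where $\alpha,\beta$ are even measurable functions with values in $[-1,1]$. Thus $I$ is an Isaacs operator with ellipticity constants $1\pm10\gamma$. It has the same translation, rotation and scaling symmetries as the fractional Laplacian.

\begin{theorem}\label{th:nonlocal}
For all $d\ge1$ and $\sigma\in(0,2)$ there is $c\in(0,1+2^\sigma)$ with the following property. For every $\gamma\in(0,1/20]$ there are $\kappa>0$ and a mixing medium $f$ on $\R^d$ such that, with probability $1$, the solutions of \eqref{eq:nonlocal}, \eqref{eq:I} satisfy
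\[
\liminf_{\eps\to0}u^\eps(0)\le-\kappa,\qquad \limsup_{\eps\to0}u^\eps(0)\ge\kappa .
\]
\end{theorem}

\begin{theorem}\label{th:boundary}
Let $d\ge2$ and $F(X)=\tr X+\gamma(|X_{11}|-|X_{1d}|)$, where $\gamma>0$ is sufficiently small. For each of the two boundary operators $\Bc$ there is a mixing medium $f$ on $\R^{d-1}$ such that, with probability $1$, the solutions of \eqref{eq:boundary} satisfy
\[
\liminf_{\eps\to0}u^\eps(e_d/2)\le-\tfrac1{10},\qquad \limsup_{\eps\to0}u^\eps(e_d/2)\ge\tfrac1{10}.
\]
\end{theorem}

So the failure occurs arbitrarily close to the fractional Laplacian and the Laplacian, and in the lowest possible dimensions. The next theorem answers the question on the ABP estimate. We call the kernel in \eqref{eq:L} \textit{homogeneous} if $a(x,y)$ depends on $y$ only through $y/|y|$.

\begin{theorem}\label{th:abp}
Let $d\ge1$, $\sigma\in(0,2)$ and $0<\lambda<\Lambda$. Consider operators \eqref{eq:L}, Borel sets $A\subset B_1$ and functions $u\in C_b^2(\R^d)$ such that
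\begin{equation}\label{eq:abp}
-Lu\le\ONE_A\ \text{ in }B_1,\qquad u\le0\ \text{ outside }B_1.
\end{equation}
\begin{enumerate}
\item[(a)] There are $\kappa>0$ and triples $(L_n,A_n,u_n)$ satisfying \eqref{eq:abp} with $|A_n|\to0$ and $u_n(0)\ge\kappa$.
\item[(b)] If the kernel of $L$ is homogeneous, then \eqref{eq:abp} implies
\[
\sup u\le \frac{C(d,\sigma,\lambda,\Lambda)}{\log(1+1/|A|)}.
\]
\end{enumerate}
\end{theorem}

Part (a) excludes every bound of $\sup u$ by $\|Lu\|_{L^p}^\theta\|Lu\|_{L^\infty}^{1-\theta}$ with $p<\infty$, $\theta>0$. Part (b) requires no regularity of $a$ in $x$ or in $y/|y|$, and it shows that our counterexample cannot be reproduced by the same mechanism with homogeneous kernels.

The design of the medium is taken from Bakhtin and Li \cite{BL}, who build on Ziliotto \cite{Zil}. Poissonian points carry channels of two types and of unbounded size. The channels occupy a summable fraction of space, and the strongest one prevails where they overlap. At infinitely many scales, one channel passes near the origin undisturbed by stronger ones and dictates the behavior there. What we change is the shape of a channel. Ours is a sublevel set of a Riesz product, a Cantor-like family of slabs which controls the solution in spite of its small density. Lacunary series were used in a similar way by Wolff \cite{Wolff} and by Llorente, Manfredi and Wu \cite{LMW} for $p$-harmonic functions, and Riesz products are a classical source of singular elliptic measures \cite{FKP}.

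The medium is constructed in Section~\ref{sec:construction}. Theorems~\ref{th:nonlocal}, \ref{th:boundary} and \ref{th:abp}(a) are proved in Section~\ref{sec:solutions}, and Theorem~\ref{th:abp}(b) in Section~\ref{sec:homogeneous}. Section~\ref{sec:discussion} compares the construction with that of \cite{BL}.

\section{Construction and mixing}\label{sec:construction}

The mean of a $2\pi$-periodic function on $\R$ is denoted by $\av{\cdot}$. We regard such functions as functions of $x_1$ in any dimension. A \textit{profile} is a smooth $2\pi$-periodic function $g$ with
\[
|g|\le\tfrac12,\qquad \av{(1+g)^{-1}}<1 .
\]
If $g$ is smooth and periodic with $\av g>0$, then $\theta g$ is a profile for all small $\theta>0$, since $\av{(1+\theta g)^{-1}}=1-\theta\av g+O(\theta^2)$.

Given a profile and an integer $N\ge2$, we set $P_0=1$ and
\[
P_n(x)=\prod_{j=0}^{n-1}\big(1+g(N^jx)\big),\qquad x\in\R .
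\]
Then $\frac12\le P_{n+1}/P_n\le\frac32$ and
\begin{equation}\label{eq:telescope}
\sum_{j=0}^{n-1}P_j(x)g(N^jx)=P_n(x)-1 .
\end{equation}

\begin{lemma}\label{lem:riesz}
For every profile there are $C$ and $\rho\in(0,1)$ such that for all sufficiently large $N$, all $n\ge0$ and all $x,h\in\R$,
\begin{gather}
|P_n'|\le CN^{n-1}P_n,\qquad |P_n''|\le CN^{2n-2}P_n,\label{eq:P1}\\
P_n(x+h)\le C(1+N^n|h|)^{\log3/\log N}P_n(x),\label{eq:P2}\\
\av{1/P_n}\le\rho^n.\label{eq:P3}
\end{gather}
\end{lemma}

\begin{proof}
Differentiating $\log P_n=\sum_{j<n}\log(1+g(N^j\cdot))$ once and twice gives \eqref{eq:P1}. In the ratio $P_n(x+h)/P_n(x)$, the factors with $N^j|h|\le1$ contribute at most $\exp(C\sum N^j|h|)\le e^{2C}$. There are at most $\log_N(1+N^n|h|)$ other factors, each bounded by $3$. This gives \eqref{eq:P2}.

Finally, split $[0,2\pi]$ into $N^n$ equal intervals. On each of them $g(N^n\cdot)$ runs through one period, while $P_n$ changes by a factor of at most $e^{2\pi C/N}$. Hence
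\[
\av{1/P_{n+1}}\le e^{2\pi C/N}\av{(1+g)^{-1}}\av{1/P_n},
\]
and \eqref{eq:P3} follows for large $N$.
\end{proof}

We now construct a field on $\R^{d'}$, where $d'$ will be $d$ or $d-1$. The input consists of two profiles $g^+,g^-$ and an integer $N$ that is large enough for both. Let $P_n^\pm$ be the corresponding products and let $\rho$ be the larger of the two constants in \eqref{eq:P3}. We identify the signs $\pm$ with $\pm1$. For $k\ge1$, put
\[
n_k=3^k,\qquad \ell_k=N^{n_k},\qquad s_k=(-1)^k,\qquad p_k(x)=P^{s_k}_{n_k}(x_1/\ell_k^2).
\]
The function $p_k$ has period $2\pi\ell_k^2$, and $\ell_{k+1}=\ell_k^3$. By \eqref{eq:P1}, for large $N$,
\begin{equation}\label{eq:slow}
p_k(x+h)\le2p_k(x),\qquad |h|\le\ell_k .
\end{equation}

Let $\Pi_k$, $k\ge1$, be independent Poisson point processes on $\R^{d'}$ with intensities $\ell_{k+1}^{-d'}$. To $z\in\Pi_k$ we attach the \textit{channel}
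\[
T(z,k)=\{x:\ |x-z|<\ell_{k+1},\ p_k(x-z)<8\},
\]
with \textit{strength} $k$ and \textit{sign} $s_k$.

\begin{lemma}\label{lem:count}
The expected number of channels of strength $k$ that meet a given ball of radius at most $\ell_k$ is at most $C\rho^{n_k}$. In particular, with probability $1$, every bounded set meets finitely many channels.
\end{lemma}

\begin{proof}
Let $x$ be the center of the ball. If $T(z,k)$ meets it, then $|x-z|<2\ell_{k+1}$ and, by \eqref{eq:slow}, $p_k(x-z)<16$. By \eqref{eq:P3} and Markov's inequality, the last condition holds on a fraction at most $16\rho^{n_k}$ of each period. The period is $O(\ell_{k+1})$, so these $z$ form a set of volume at most $C\ell_{k+1}^{d'}\rho^{n_k}$. The second claim follows because $\sum_k\rho^{n_k}<\infty$.
\end{proof}

Let $\tilde f(x)$ be the sign of the strongest channel containing $x$, and let $\tilde f(x)=0$ if there is none. Channels of equal strength have equal signs, so ties do not matter. Our field is
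\[
f=\zeta*\tilde f,
\]
where $\zeta$ is a smooth probability density supported in $B_1$.

\begin{lemma}\label{lem:mixing}
The field $f$ is a mixing medium with $\tau=\log(1/\rho)/(3\log N)$.
\end{lemma}

\begin{proof}
Only \eqref{eq:mixing} needs a proof, and only for large $|y|$. Let $\mu$ be the expected number of channels meeting both $B_{r+1}(0)$ and $B_{r+1}(y)$. If these channels are deleted, the restrictions of $f$ to $B_r(0)$ and $B_r(y)$ become independent. The deletion changes the configuration with probability at most $\mu$, so the left-hand side of \eqref{eq:mixing} is at most $3\mu$. For large $|y|$, a deleted channel of strength $k$ has $\ell_{k+1}\ge|y|/4$ and therefore $\ell_k\ge r+1$. Since $\rho^{n_k}=\ell_{k+1}^{-\tau}$, Lemma~\ref{lem:count} gives
\[
\mu\le C\sum_{k:\,\ell_{k+1}\ge|y|/4}\ell_{k+1}^{-\tau}\le C|y|^{-\tau}.\qedhere
\]
\end{proof}

The following lemma contains all that we will need to know about $f$.

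\begin{lemma}\label{lem:good}
With probability $1$, for each sign $s$ there are infinitely many $k$ with $s_k=s$ for which some $z_k\in\R^{d'}$ satisfies
\begin{equation}\label{eq:good}
s f(x)\ge1-\tfrac12\,p_k(x-z_k),\qquad |x|\le\ell_{k+1}/2 .
\end{equation}
\end{lemma}

\begin{proof}
The events that $\Pi_k$ has a point $z_k$ with $|z_k|\le\ell_{k+1}/4$ are independent and have the same positive probability. Hence they occur for infinitely many even $k$ and infinitely many odd $k$. By Lemma~\ref{lem:count}, a channel of strength greater than $k$ meets $B_{\ell_{k+1}}$ with probability at most $C\sum_{j>k}\rho^{n_j}$. This is summable in $k$, so it happens for finitely many $k$ only.

Take $k$ for which $z_k$ exists and no stronger channel meets $B_{\ell_{k+1}}$. Let $|x|\le\ell_{k+1}/2$. If $p_k(x-z_k)<4$, then $B_1(x)\subset T(z_k,k)\cap B_{\ell_{k+1}}$ by \eqref{eq:slow}, and so $f(x)=s_k$. If $p_k(x-z_k)\ge4$, the right-hand side of \eqref{eq:good} is at most $-1$.
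\end{proof}

\section{Large-scale behavior of solutions}\label{sec:solutions}

To exploit \eqref{eq:good}, we need barriers of small amplitude that turn the Riesz product into a constant. They are provided by the next two lemmas, in which $P_n$ is built from the profile $g$ and the integer $N$.

\begin{lemma}\label{lem:barrier}
Let $\Psi:\R^2\to\R$ be Lipschitz and positively homogeneous of degree one, and let
\[
Ju(x)=\int_{\R^d}\Psi\big(\delta u(x,y),\delta u(x,2y)\big)\frac{dy}{|y|^{d+\sigma}} .
\]
Suppose that $\av{J\varphi}>0$ for some smooth $2\pi$-periodic function $\varphi$ of $x_1$. Then there is a profile $g$ such that for every sufficiently large $N$ there are smooth periodic functions $W_n$ of $x_1$ with
\[
C_0:=\sup_n\|W_n\|_\infty<\infty,\qquad JW_n\ge P_n-1 .
\]
\end{lemma}

For the boundary problems, write $Q(X)=|X_{11}|-|X_{1d}|$ and $F^s(X)=sF(sX)=\tr X+s\gamma Q(X)$. Let $\nu=0$ in the Dirichlet case and $\nu=1$ in the Neumann case.

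\begin{lemma}\label{lem:barrier2}
Let $s=\pm$ and let $\gamma>0$ be sufficiently small. There is a profile $g$ such that for every sufficiently large $N$ there are smooth functions $W_n(x_1,x_d)$, $n\ge1$, on $\{x_d\ge0\}$ with
\[
F^s(D^2W_n)>0,\qquad W_n\le1,\qquad \Bc W_n=1-P_n\ \text{ on }\{x_d=0\},
\]
and $|W_n|\le Ce^{-x_d/2}$ for $x_d\ge1$, where $C$ does not depend on $n$.
\end{lemma}

\begin{proof}[Derivation of Theorem~\ref{th:nonlocal} from Lemma~\ref{lem:barrier}]
For a smooth periodic $\varphi$, put
\[
a_1(\varphi)=\Big\langle\int|\delta\varphi(\cdot,y)|\frac{dy}{|y|^{d+\sigma}}\Big\rangle,\qquad
a_2(\varphi)=\Big\langle\int|\delta\varphi(\cdot,y)+\delta\varphi(\cdot,2y)|\frac{dy}{|y|^{d+\sigma}}\Big\rangle .
\]
The linear part of $I\varphi$ has mean zero, so $\av{I\varphi}=\gamma(ca_1(\varphi)-a_2(\varphi))$. The triangle inequality gives $a_2\le(1+2^\sigma)a_1$, with equality exactly when $\delta\varphi(x,y)$ and $\delta\varphi(x,2y)$ never have opposite signs.

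Equality holds for $\varphi_-=\cos x_1$, because $\delta\varphi_-(x,y)=-2\cos x_1\,(1-\cos y_1)$. It fails for $\varphi_+=\cos x_1+\cos2x_1$, for which the two differences at $x_1=\pi$, $y_1=\pi/2$ are $-2$ and $4$. We fix $c$ strictly between $a_2(\varphi_+)/a_1(\varphi_+)$ and $1+2^\sigma$. Then $\av{I\varphi_+}>0>\av{I\varphi_-}$.

Lemma~\ref{lem:barrier} now applies to both operators $I^su=sI(su)$, $s=\pm$, with $\varphi=s\varphi_s$. It gives profiles $g^s$ and, for a common large $N$, functions $W_n^s$ bounded by a common $C_0$. Let $f$ be the field of Section~\ref{sec:construction} with these data and $d'=d$. Fix $U\in C_c^\infty(B_1)$ with $\kappa:=U(0)>0$ and $\Mc^-U\ge-1/4$. A small multiple of a bump function will do.

Fix $s$, take $k$ as in Lemma~\ref{lem:good}, and set $\eps=2/\ell_{k+1}$ and $\eta=\eps\ell_k^2=2/\ell_k$. Define
\[
P(x)=P^s_{n_k}\Big(\frac{x-\eps z_k}{\eta}\Big),\qquad
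w(x)=U(x)+\frac{\eta^\sigma}2\Big(W^s_{n_k}\Big(\frac{x-\eps z_k}{\eta}\Big)-C_0\Big).
\]
By ellipticity, scaling and \eqref{eq:good},
\[
-I^sw\le\tfrac14-\tfrac12(P-1)<1-\tfrac12P\le sf(x/\eps)\quad\text{in }B_1 .
\]
Also $w\le0$ outside $B_1$. The function $su^\eps$ solves $-I^s(su^\eps)=sf(x/\eps)$. If $w-su^\eps$ had a positive maximum, a vertical translate of $w$ would touch $su^\eps$ from below, globally, at a point of $B_1$. This contradicts the strict inequality above. Hence
\[
su^\eps(0)\ge w(0)\ge\kappa-C_0\eta^\sigma .
\]
It remains to let $k\to\infty$ for each of the two signs.
\end{proof}

\begin{proof}[Derivation of Theorem~\ref{th:abp}(a) from Lemma~\ref{lem:barrier}]
The lemma applies to $J=\Mc^+$ and $\varphi=\cos x_1$, since $\av{\Mc^+\varphi}=\frac12(\Lambda-\lambda)a_1(\varphi)>0$. Take $U\in C_c^\infty(B_1)$ with $U(0)>0$ and $\Mc^-U\ge-1$. Fix $\eta\in(0,1)$ with $4C_0\eta^\sigma\le U(0)$, and let
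\[
u_n=\tfrac12\Big(U+\eta^\sigma\big(W_n(\cdot/\eta)-C_0\big)\Big),\qquad A_n=\{x\in B_1:\ P_n(x_1/\eta)<2\}.
\]
Then $u_n\le0$ outside $B_1$ and $u_n(0)\ge U(0)/4$. In $B_1$ we have $\Mc^+u_n\ge\frac12P_n(\cdot/\eta)-1\ge-\ONE_{A_n}$, and $|A_n|\le C\rho^n$ by \eqref{eq:P3}. Finally, $\Mc^+u_n=L_nu_n$, where the coefficient of $L_n$ equals $\Lambda$ if $\delta u_n(x,y)>0$ and $\lambda$ otherwise.
\end{proof}

\begin{proof}[Derivation of Theorem~\ref{th:boundary} from Lemma~\ref{lem:barrier2}]
Let $f$ be built with $d'=d-1$ from the two profiles given by the lemma and a common large $N$. Comparison with $\pm(1-x_d)$ gives $|u^\eps|\le1$. We may assume that $\gamma\le1/4$. Then
\[
\tfrac12\tr Y\le F^s(X+Y)-F^s(X)\le\tfrac32\tr Y,\qquad Y\ge0 .
\]
Let $R^2=108d$ and
\[
U(x)=\frac{1-x_d}3-\frac2{R^2}\Big(|x'|^2+3d(1-x_d^2)\Big).
\]
The ellipticity bounds give $F^s(X+D^2U)\ge F^s(X)+6/R^2$ for all $X$. Also $U(e_d/2)=1/8$, and $\Bc U\le1/3$ on $\{x_d=0\}$.

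Fix $s$, take $k$ as in Lemma~\ref{lem:good}, and set $\eps=2R/\ell_{k+1}$ and $\eta=\eps\ell_k^2=2R/\ell_k$. On the cylinder $\{|x'|\le R,\ 0\le x_d\le1\}$ we compare $su^\eps$ with
\[
w(x)=U(x)+\frac{\eta^\nu}2\,W^s_{n_k}\Big(\frac{x-(\eps z_k,0)}\eta\Big)-\frac1{100}.
\]
For large $k$, the middle term is at most $1/2$ everywhere, and at most $1/100$ in absolute value where $x_d\ge1/2$. We therefore have $F^s(D^2w)>0$ in the cylinder, $w\le0$ on its top, and $w\le\frac13-2+\frac12<-1$ on its lateral boundary. On the bottom, \eqref{eq:good} gives
\[
\Bc w\le\tfrac13+\tfrac12\big(1-p_k(x'/\eps-z_k)\big)<sf(x'/\eps).
\]
The function $su^\eps$ solves \eqref{eq:boundary} with $F^s$ and $sf$ in place of $F$ and $f$. By the definition of a viscosity supersolution, $w-su^\eps$ cannot have a positive maximum on the cylinder. Thus $su^\eps(e_d/2)\ge\frac18-\frac2{100}>\frac1{10}$.
\end{proof}

It remains to prove the two lemmas. In both proofs, $C$ does not depend on $N$, $n$, $j$ or the point under consideration.

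\begin{proof}[Proof of Lemma~\ref{lem:barrier}]
The function $J\varphi$ is continuous and periodic with positive mean. So there are $\mu>0$ and a smooth periodic $g$ with $\av g>0$ and $g\le J\varphi-\mu$. Multiplying $\varphi$, $g$ and $\mu$ by a small constant, we may assume that $g$ is a profile. Put
\[
W_n=\sum_{j=0}^{n-1}w_j,\qquad w_j(x)=N^{-j\sigma}P_j(x_1)\varphi(N^jx_1).
\]
Since $P_j\le(3/2)^j$, we have $\|W_n\|_\infty\le2\|\varphi\|_\infty$ when $N^\sigma\ge3$.

Fix $x$, and let $\varphi_j=N^{-j\sigma}P_j(x_1)\varphi(N^j\cdot)$ be the function $w_j$ with its amplitude frozen at $x$. By scaling, $J\varphi_j(x)=P_j(x_1)(J\varphi)(N^jx_1)$. Introduce the disjoint shells $S_j=\{N^{-j-1/2}\le|y|<N^{-j+1/2}\}$ and the seminorms
\[
\|v\|_S=\int_S\big(|\delta v(x,y)|+|\delta v(x,2y)|\big)\frac{dy}{|y|^{d+\sigma}} .
\]
In the integral defining $JW_n(x)$, we replace $W_n$ by $\varphi_j$ on $S_j$ for each $j<n$, and by $0$ elsewhere. Since $\Psi$ is Lipschitz and $\Psi(0,0)=0$,
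\begin{equation}\label{eq:shells}
\Big|JW_n(x)-\sum_{j<n}J\varphi_j(x)\Big|\le C\sum_{j<n}\Big(\|w_j\|_{S_j^c}+\|\varphi_j\|_{S_j^c}+\|w_j-\varphi_j\|_{S_j}\Big).
\end{equation}

To estimate the $j$th term, we change variables to $z=N^jy$ and put
\[
\chi(z)=\frac{P_j(x_1+N^{-j}z_1)}{P_j(x_1)},\qquad \psi(z)=\varphi(N^jx_1+z_1).
\]
The three seminorms, divided by $P_j(x_1)$, become those of $\chi\psi$, $\psi$ and $(\chi-1)\psi$ at the point $0$, taken over $S_0^c$, $S_0^c$ and $S_0$. For large $N$, \eqref{eq:P1} and \eqref{eq:P2} give
\[
\chi(0)=1,\qquad |\nabla\chi|+|D^2\chi|\le C\chi/N,\qquad \chi(z)\le C(1+|z|)^{\sigma/2}.
\]
Consequently, the second differences of $\chi\psi$ and $\psi$ at $0$ are at most $C\min(|z|^2,|z|^{\sigma/2})$. Their integrals over $S_0^c$ are at most $C(N^{-(2-\sigma)/2}+N^{-\sigma/4})$.

On $\{|z|\le2\sqrt N\}$ we have $|\log\chi|\le CN^{-1/2}$, so the $C^2$ norm of $(\chi-1)\psi$ there is at most $CN^{-1/2}$. Its second differences on $S_0$ are at most $CN^{-1/2}\min(|z|^2,1)$, and their integral is at most $CN^{-1/2}$.

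Thus, for large $N$, the right-hand side of \eqref{eq:shells} is at most $\mu\sum_{j<n}P_j(x_1)$. By \eqref{eq:telescope},
\[
JW_n(x)\ge\sum_{j<n}P_j(x_1)\big((J\varphi)(N^jx_1)-\mu\big)\ge P_n(x_1)-1 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:barrier2}]
We write $(x,t)$ for $(x_1,x_d)$, and $\av\cdot$ for the mean in $x$. We first construct a barrier on a single scale. The function
\[
h=e^{-t}\cos x-\tfrac s{27}\,e^{-3t}\cos3x
\]
is harmonic. With $b=-\frac s3e^{-2t}$,
\[
h_{xx}=-e^{-t}(\cos x+b\cos3x),\qquad h_{xt}=e^{-t}(\sin x+b\sin3x).
\]
Since $|b|\le1/3$, the two brackets have the signs of $\cos x$ and $\sin x$. The means of their absolute values are therefore $\frac2\pi-\frac{2b}{3\pi}$ and $\frac2\pi+\frac{2b}{3\pi}$. So $q:=sQ(D^2h)$ satisfies
\[
|q|\le Ce^{-t},\qquad \av{q(\cdot,t)}=\tfrac4{9\pi}e^{-3t}>0 .
\]

For $\beta>0$, choose a real trigonometric polynomial $q_0$ in $x$, with coefficients in $C_c^\infty([0,\infty))$, such that $|q-q_0|\le\beta e^{-t/2}$. Let $G=q_0-3\beta e^{-t/2}$. Then $2\beta e^{-t/2}\le q-G\le4\beta e^{-t/2}$. We fix $\beta$ so small that
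\begin{equation}\label{eq:means}
\int_0^\infty t\,\av{G(\cdot,t)}\,dt>0,\qquad \int_0^\infty\av{G(\cdot,t)}\,dt>0 .
\end{equation}
Define $\psi$ by its finitely many Fourier coefficients in $x$:
\[
\psi_l(t)=-\int_t^\infty\frac{\sinh(l(r-t))}l\,G_l(r)\,dr,
\]
where the kernel is $r-t$ for $l=0$. Then $\Delta\psi=-G$, the function $\psi$ and its derivatives are $O(e^{-t/2})$, and $\psi_x$ vanishes for large $t$. For $\varphi=h+\gamma\psi$ and small $\gamma$,
\[
F^s(D^2\varphi)\ge\gamma(q-G)-C\gamma^2e^{-t/2}\ge\gamma\beta e^{-t/2}.
\]
Let $g=-\Bc\varphi(\cdot,0)$. Its mean is $\gamma$ times the first integral in \eqref{eq:means} if $\nu=0$, and $\gamma$ times the second if $\nu=1$. After multiplying $\varphi$ by a small constant, we may assume that $g$ is a profile, $|\varphi|\le1/2$, and $F^s(D^2\varphi)\ge\mu e^{-t/2}$ for some $\mu>0$.

Now put
\[
W_n(x,t)=\sum_{j=0}^{n-1}N^{-j\nu}P_j(x)\varphi(N^jx,N^jt).
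\]
The boundary condition is \eqref{eq:telescope}, and the bound for $t\ge1$ follows from $P_j\le(3/2)^j$. To check the equation, fix $(x,t)$ and write
\[
K_j=N^{j(2-\nu)}P_j(x),\qquad E_j=e^{-N^jt/2},\qquad X_j=K_j(D^2\varphi)(N^jx,N^jt).
\]
Then $F^s(X_j)\ge\mu K_jE_j$. By \eqref{eq:P1},
\[
\Big|D^2W_n-\sum_{j<n}X_j\Big|\le \frac CN\sum_{j<n}K_jE_j .
\]
Let $|X|_*=|X_{11}|+|X_{1d}|$. Since $\varphi_{xx}$ and $\varphi_{xt}$ are $O(e^{-t})$, we have $|X_j|_*\le CK_jE_j^2$. Since $K_i\le2K_{i+1}/N$, we also have $|\sum_{i<j}X_i|_*\le CK_j/N$. Applying
\[
|Q(X+Y)-Q(X)-Q(Y)|\le2\min(|X|_*,|Y|_*)\le2\sqrt{|X|_*|Y|_*}
\]
to $X=\sum_{i<j}X_i$ and $Y=X_j$, and summing over $j$, we obtain
\[
F^s(D^2W_n)\ge\sum_{j<n}\big(\mu-CN^{-1/2}\big)K_jE_j>0
\]
for large $N$.

It remains to show that $W_n\le1$. If $\nu=1$, then $|W_n|\le\frac12\sum_j(3/(2N))^j\le1$. If $\nu=0$, then $W_n$ is periodic in $x$, tends to $0$ as $t\to\infty$, and is less than $1$ at $t=0$. It has no interior maximum because $F^s(D^2W_n)>0$, so again $W_n\le1$.
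\end{proof}

\section{Homogeneous kernels}\label{sec:homogeneous}

In this section we prove Theorem~\ref{th:abp}(b). Constants depend only on $d,\sigma,\lambda,\Lambda$. Let $\T=\R^d/\Z^d$. We consider coefficients $a(x,\theta)\in[\lambda,\Lambda]$, with $x\in\T$ and $|\theta|=1$, that are even and measurable in $\theta$, and continuous in $x$ uniformly in $\theta$. The operator \eqref{eq:L} with coefficient $a(x,y/|y|)$ is denoted by $L_a$.

\begin{lemma}\label{lem:entropy}
For every such $a$ and every $x_0\in\T$, there is a probability measure $m$ on $\T$ such that
\begin{equation}\label{eq:resolvent}
\int(\psi-L_a\psi)\,dm=\psi(x_0),\qquad\psi\in C^2(\T),
\end{equation}
and $m(E)\le C/\log(1+1/|E|)$ for every nonempty open $E\subset\T$.
\end{lemma}

\begin{proof}[Derivation of Theorem~\ref{th:abp}(b) from Lemma~\ref{lem:entropy}]
Fix $r<1/4$ so small that the lemma gives $m(B_r)\le1/2$. Replacing $u$ by $r^\sigma u(\cdot/r)$, we may assume that \eqref{eq:abp} holds with $B_r$ in place of $B_1$ and with a set of measure at most $|A|$.

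Let $\Hc u(x)$ be the supremum of $Lu(x)$ over all homogeneous kernels. It is continuous, because $x\mapsto\delta u(x,\cdot)$ is continuous with values in $L^1(|y|^{-d-\sigma}dy)$. The open set $E=\{x\in B_r:\Hc u(x)<0\}$ satisfies $|E|\le|A|$, and $\Hc u\ge-\ONE_E$ in $B_r$.

Given $\beta>0$, choose a smooth convex $\Theta$ that vanishes on $(-\infty,0]$ and satisfies $0\le\Theta'\le1$ and $\Theta(t)\ge t-\beta$. The function $\Theta(u)$ vanishes outside $B_r$. Let $v\in C^2(\T)$ be its periodization. For $x\in B_r$, convexity gives $\delta v(x,y)\ge\Theta'(u(x))\,\delta u(x,y)$. At the other points of $\T$, the function $v$ takes its minimal value $0$. Hence $\Hc v\ge-\ONE_E$ on $\T$.

A partition of unity in $x$ produces a coefficient $a$ as above with $L_av\ge\Hc v-\beta$. Applying \eqref{eq:resolvent} at a maximum point $x_0$ of $v$, we get
\[
\max v\le m(B_r)\max v+m(E)+\beta .
\]
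Therefore $\sup u\le\max v+\beta\le C/\log(1+1/|A|)+3\beta$, and we let $\beta\to0$.
\end{proof}

The proof of the lemma tests the adjoint equation with the logarithm of the density, as Bogachev and R\"ockner \cite{BR} do for diffusions with regular coefficients. We obtain the missing regularity by smoothing the density and the coefficient together. The idea that a density can concentrate only where the coefficient keeps oscillating was suggested by \cite{DR}.

\begin{proof}[Proof of Lemma~\ref{lem:entropy}]
By the maximum principle, $\|\psi\|_\infty\le\|\psi-L_a\psi\|_\infty$. So $\psi-L_a\psi\mapsto\psi(x_0)$ is a functional of norm one on a subspace of $C(\T)$, and it maps $1$ to $1$. Any Hahn--Banach extension is a probability measure $m$ satisfying \eqref{eq:resolvent}.

Let $\Gamma_t$ be the heat kernel on $\T$ of the operator $L_1$ with coefficient $1$. It is smooth, even and positive, and $\Gamma_t\le Ct^{-d/\sigma}$ for $0<t\le1$. Put
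\[
m_t=\Gamma_t*m,\qquad a_t(\cdot,\theta)=\frac{\Gamma_t*(a(\cdot,\theta)m)}{m_t}\in[\lambda,\Lambda].
\]
Applying \eqref{eq:resolvent} to $\Gamma_t*\psi$ gives
\begin{equation}\label{eq:smoothed}
\int(\psi-L_{a_t}\psi)\,m_t\,dx=\int\psi(x)\,\Gamma_t(x-x_0)\,dx .
\end{equation}
We write $\dbl G=\int_\T\int_{\R^d}G\,|y|^{-d-\sigma}\,dy\,dx$. Inside these brackets, a prime means that $x$ is replaced by $x+y$, and $a_t$ is evaluated at $\theta=y/|y|$. A translation in $x$ shows that
\begin{equation}\label{eq:parts}
-\int m_tL_{a_t}\psi\,dx=\dbl{(m_ta_t-m_t'a_t')(\psi-\psi')}.
\end{equation}
The same identity holds with $a_t\equiv1$ and any smooth function in place of $m_t$. Since $\partial_tm_t=L_1m_t$, the entropy $H(t)=\int m_t\log m_t\,dx\ge0$ satisfies
\[
-\frac{dH}{dt}=D(t):=\dbl{(m_t-m_t')(\log m_t-\log m_t')}.
\]

Let us bound $D$. For numbers $p\ge p'>0$ and $\alpha,\alpha'\in[\lambda,\Lambda]$, we have $p'\log(p/p')\le p-p'$, and hence
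\begin{align*}
(p\alpha-p'\alpha')\log\frac p{p'}&=\alpha(p-p')\log\frac p{p'}+p'(\alpha-\alpha')\log\frac p{p'}\\
&\ge\frac\lambda2(p-p')\log\frac p{p'}-\frac{p'}{2\lambda}(\alpha-\alpha')^2 .
\end{align*}
Take $\psi=\log m_t$ in \eqref{eq:smoothed} and \eqref{eq:parts}. Using $H\ge0$ and $m_t\le\|\Gamma_t\|_\infty$, we find
\begin{equation}\label{eq:D}
\frac\lambda2D(t)\le\frac1{2\lambda}\dbl{\min(m_t,m_t')(a_t-a_t')^2}+\log\|\Gamma_t\|_\infty .
\end{equation}

Next, fix $\theta$ and write $b=a_t(\cdot,\theta)$. Both $m_t$ and $m_tb$ solve the heat equation for $L_1$, so
\[
-\frac d{dt}\int m_tb^2\,dx=\int\big(b^2L_1m_t-2bL_1(m_tb)\big)dx=\dbl{(m_t+m_t')(b-b')^2}=:V_\theta(t).
\]
In particular, $\int_0^1V_\theta(t)\,dt\le\Lambda^2$. For $\bar x=x+r\theta$ and any $z$,
\[
\min(m_t(x),m_t(\bar x))\big(b(x)-b(\bar x)\big)^2\le2m_t(x)\big(b(x)-b(z)\big)^2+2m_t(\bar x)\big(b(\bar x)-b(z)\big)^2 .
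\]
Average this over $z$ in the ball with diameter $[x,\bar x]$, and integrate with respect to $r^{-1-\sigma}dr\,dx$. The right-hand side becomes at most
\[
C\int_\T\int_0^\infty\int_{|y|\le r}m_t(x)\big(b(x)-b(x+y)\big)^2\,dy\,\frac{dr}{r^{d+1+\sigma}}\,dx\le CV_\theta(t).
\]
Integrating over $\theta$, we see that the bracket in \eqref{eq:D} is at most $C\int V_\theta(t)\,d\theta$. This is the step that needs homogeneity: the same function $b$ serves all jump lengths $r$.

It follows that $\int_0^1D(t)\,dt\le C$. Since $H(1)\le\log\|\Gamma_1\|_\infty$, we get $H(t)\le C$ for all $t\in(0,1]$. The entropy inequality $\int\psi\,m_t\,dx\le H(t)+\log\int e^\psi dx$, with $\psi=\ONE_E\log(1+1/|E|)$, gives
\[
\log(1+1/|E|)\int_Em_t\,dx\le C+\log2 .
\]
As $t\to0$, the measures $m_t\,dx$ converge weakly to $m$. Since $E$ is open, the lemma follows.
\end{proof}

\section{Discussion}\label{sec:discussion}

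In \cite{BL}, a channel is a thin rectangle, and a trajectory that enters it stays inside until it meets a stronger one or reaches the end. A uniformly elliptic process leaves any thin set at once. Our channels work because it can be made to return. In the game associated with \eqref{eq:I}, a player can bias the jumps of length about $N^{-j}$ separately for each $j$. Heuristically, each bias moves the occupation measure slightly toward the places where $g(N^jx_1)$ is negative, and many such biases together concentrate it where $P_n$ is small. Lemma~\ref{lem:barrier} is the rigorous form of this picture. The two channel types, horizontal and vertical in \cite{BL,Zil}, correspond here to two profiles, one for each player.

This also explains the contrast with \cite{CSW} and with Theorem~\ref{th:abp}(b). A diffusion matrix, or a homogeneous kernel, has to serve all scales at once. A general kernel offers a separate choice on each shell $S_j$, and a boundary problem offers one on each layer $x_d\approx N^{-j}$.

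The strengths in \cite{BL} have a Pareto law. We take them lacunary, as in \cite{Zil} and in the Poissonian example of \cite{BHT}. Then a stronger channel is unlikely to come near the whole region controlled by a weaker one, and Lemma~\ref{lem:good} reduces to the Borel--Cantelli lemmas. The price is a small mixing exponent $\tau$, which we have not tried to optimize. Note that \eqref{eq:mixing} concerns windows of a fixed size. Windows comparable to their distance remain dependent, and our media do not have finite range of dependence.

Our counterexamples need channels of both signs, so they say nothing about convex or concave operators. For homogeneous kernels, Theorem~\ref{th:abp}(b) is an estimate of the kind used in \cite{Sch}, and we expect homogenization to hold in every stationary ergodic medium. We have not carried out that argument here.

\end{document}
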